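\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=30mm,vmargin=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ms}{\mathscr}
\newcommand{\mc}{\mathcal}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\LD}{\mathcal{LD}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{C*-simplicity of locally compact piecewise full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Garrido and Reid introduced a class $\ms A$ of non-discrete totally disconnected locally compact (t.d.l.c.) groups of homeomorphisms of the Cantor space. It contains every non-discrete, compactly generated, second-countable t.d.l.c.\ group with a faithful minimal piecewise full action on that space, together with its simple derived group. We prove that every group in $\ms A$ has simple reduced C*-algebra. No self-similarity is assumed, and there is no restriction on the compact open subgroups. It follows that every non-discrete, compactly generated, locally decomposable simple group is an open subgroup of a C*-simple group of the same kind, and that its group of germs is C*-simple.
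\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

\begin{defn}
A unitary representation of a locally compact group $G$ is \textbf{tempered} if it is weakly contained in the regular representation $\lambda_G$. The group is \textbf{C*-simple} if $C^*_r(G)$ is simple, or equivalently, if every non-zero tempered representation weakly contains $\lambda_G$.
\end{defn}

For discrete groups this property is well understood. Powers \cite{Powers} established it for non-abelian free groups, and it is equivalent to freeness of the action on the Furstenberg boundary \cite{KK,BKKO}. Le Boudec and Matte Bon \cite{LBMB} proved it for countable groups of homeomorphisms whose rigid stabilisers are non-amenable.

Much less is known for non-discrete groups. Raum showed that a C*-simple group is totally disconnected \cite{Raum1} and, unless trivial, has no cocompact amenable closed subgroup \cite{Raum2}. The second obstruction rules out simple algebraic groups over local fields and automorphism groups of regular trees. Non-discrete examples were constructed by Suzuki \cite{Suz1,Suz2}, who showed that every t.d.l.c.\ group is open in a C*-simple one; see also \cite{Muk}. These constructions do not address the class $\ms S$ of non-discrete, compactly generated, topologically simple t.d.l.c.\ groups, which is central to the structure theory.

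The natural candidates in $\ms S$ come from piecewise full groups (also called topological full groups). Caprace, Le Boudec and Matte Bon \cite{CLBMB} proved that Neretin's groups act freely on their Furstenberg boundaries and are not of type~I. Morando \cite{Mor} proved that Neretin's groups and several of their relatives have factorial regular representation, and recorded C*-simplicity as open already for Neretin's groups. Garrido and Reid \cite{GR} placed these examples in a general class $\ms A$. They showed that $\ms A$ meets the local isomorphism class of every locally decomposable group in $\ms S$, and deduced from \cite{CLBMB} that all its members act freely on their Furstenberg boundaries \cite[Theorem~1.8]{GR}. We prove that all its members are C*-simple.

\subsection{Overall strategy}

There are two difficulties.
\begin{itemize}
\item In a given tempered representation we need vectors that are fixed by a prescribed compact open subgroup $K$ and have small matrix coefficients outside $K$. Translating a vector changes its stabiliser, and averaging over $K$ afterwards may give zero. So Powers' averaging does not apply directly.
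\item A general group in $\ms A$ comes with no tree. We cannot assume that the Cantor space has fine partitions into finitely many shapes, or that the stabiliser of a small set acts on it in a controlled way.
\end{itemize}

To meet the first difficulty we introduce \emph{markers}. A marker is a projection in the group algebra of a compact group supported on a clopen set. A vector in its range can be modified on that set so that it survives averaging over a given compact group. This uses up the marker.

To meet the second, we show that one fixed kind of marker, in sufficient quantity, repairs any loss of invariance. The proof is an induction along a Cayley--Abels graph.

Temperedness is used only to produce markers. Producing them destroys invariance, but we show that the repair costs fewer markers than were produced.

\subsection{Main results}

Let $G$ be a t.d.l.c.\ group of homeomorphisms of a compact zero-dimensional space $X$. Its \textbf{piecewise full group} $\mathrm F(G)$ consists of the homeomorphisms that agree locally with elements of $G$, and $\mathrm A(G)\le \mathrm F(G)$ is Nekrashevych's alternating full group \cite{Nek}. The action is \textbf{locally decomposable} if, for each clopen partition of $X$, the direct product of the rigid stabilisers of the parts is an open subgroup with the product topology. The class $\ms A$ consists of the non-discrete groups $G$ with a faithful, minimal, locally decomposable action such that $\mathrm A(G)$ is a compactly generated open subgroup of $G$.

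\begin{thm}\label{thm:main}
Every group in $\ms A$ is C*-simple.
\end{thm}

This applies to Neretin's groups, to Lederle's coloured versions, and to the other piecewise full groups of \cite[Section~6]{GR} that lie in $\ms A$. Unimodularity is not required. The following special case does not mention $\ms A$.

\begin{cor}\label{cor:full}
Let $F$ be a non-discrete, compactly generated, second-countable t.d.l.c.\ group with a faithful, minimal, piecewise full action on the Cantor space. Then $F$ and its derived group are C*-simple.
\end{cor}

Non-discreteness is essential, since minimal subshifts have finitely generated infinite amenable alternating full groups \cite{JM}.

Write $\ms S_{\LD}$ for the groups in $\ms S$ that have a faithful locally decomposable action on the Cantor space. Write $\ms R_{\LD}\supseteq\ms S_{\LD}$ for the corresponding class of robustly monolithic groups, and $\ms L(G)$ for the group of germs of automorphisms of $G$ (see \cite[Sections 5 and 6]{GR}).

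\begin{cor}\label{cor:local}
Every group in $\ms S_{\LD}$ is an open subgroup of a C*-simple group in $\ms S_{\LD}$. For every $G\in\ms R_{\LD}$, the group $\ms L(G)$ is C*-simple.
\end{cor}

The $2^{\aleph_0}$ local isomorphism classes in $\ms S$ found in \cite{Many} are obtained from Smith's box product, which is locally decomposable. Each of them therefore contains a C*-simple member of $\ms S$.

\begin{cor}\label{cor:reps}
Let $G\in\ms A$ and let $K\le G$ be compact and open. Every irreducible representation of $K$ has infinite multiplicity in every non-zero tempered representation of $G$. Moreover, $G$ is not of type~I.
\end{cor}

Several ingredients have precedents. Proposition~\ref{prop:cells} refines the argument by which Caprace, Reid and Willis \cite{CRW} find minorising sets. Proposition~\ref{prop:marker} is a form of Powers' averaging that uses commuting rigid stabilisers, as in \cite{LBMB}. Comparing the superexponential order of symmetric groups with exponential indices is familiar from \cite{BCGM,Mor}. The use of hook shapes is in the spirit of \cite{AR}.

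\subsection{Structure of the article}

Section~\ref{sec:cells} finds a clopen set that has exact copies everywhere. Markers are constructed in Section~\ref{sec:markers}, used to restore invariance in Section~\ref{sec:restore}, and found in tempered representations in Section~\ref{sec:supply}. The main results are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:questions} lists two questions.

\section{Cells in the Cantor space}\label{sec:cells}

\subsection{Standing assumptions}

Fix $G\in\ms A$, acting on $X$, and put $F=\mathrm F(G)$ and $A=\mathrm A(G)$. For $H\le F$ and a clopen set $Z$, let $H[Z]$ be the subgroup of $H$ that fixes $X\setminus Z$ pointwise. We say that $g$ \textbf{displaces} $Z$ if $gZ\cap Z=\emptyset$. We use the following facts.

\begin{thm}[{\cite[Theorems 1.2, 1.7 and 8.3]{GR}}]\label{thm:GR}
The space $X$ is the Cantor space. The group $F$ is a t.d.l.c.\ group that acts locally decomposably and contains $G$ as an open subgroup. The group $A$ is simple and equals $[F,F]$. Given non-empty proper clopen sets $Z$ and $Z'$, the group $A[Z]$ is non-discrete and some element of $A$ maps $Z$ into $Z'$.
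\end{thm}

In particular $A$ acts minimally, and $A$ and $G$ are normal in $F$. Since the action is continuous, every clopen partition has a refinement invariant under any given compact subgroup.

Let $W$ be a compact open subgroup of $F[Z]$ and let $\mc Q$ be a $W$-invariant clopen partition of $Z$. The \textbf{enlargement} $\widehat W$ consists of the elements of $F[Z]$ that permute $\mc Q$ and agree with an element of $W$ on each part. Thus
\[
\widehat W\cong\prod_{\mc O}W_{\mc O}\wr\Sym(\mc O).
\]
Here $\mc O$ ranges over the $W$-orbits on $\mc Q$, and $W_{\mc O}$ is the group induced on a part $Q\in\mc O$ by its stabiliser in $W$. By local decomposability, $W[Q]$ has finite index in $W_{\mc O}$. Hence $\widehat W$ is compact.

\begin{lem}\label{lem:small}
Let $C\subseteq F$ be compact and let $Z$ be clopen.
\begin{enumerate}[(i)]
\item If every element of $C$ moves a point of $Z$, then $Z$ has a clopen partition such that every element of $C$ displaces a part.
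\item Let $M\subseteq F$ be an open set containing $C\cap F[Z]$. Then every $x\in X$ has a clopen neighbourhood $O$ with $C\cap F[Z\cup O]\subseteq M$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Each $g\in C$ displaces a non-empty clopen subset of $Z$, and so do all elements close to $g$. Take a finite subcover of $C$ and the partition generated by the corresponding subsets.

(ii) Since $X$ is perfect, the groups $F[Z\cup O]$ intersect in $F[Z]$ as $O$ shrinks to $x$. So the compact sets $(C\setminus M)\cap F[Z\cup O]$ form a filtering family with empty intersection, and one of them is empty.
\end{proof}

Taking $Z=\emptyset$ in (ii) gives the following.
\begin{equation}\label{eq:germ}
\parbox{0.85\textwidth}{If $K$ and $K'$ are compact open subgroups of $F$, then every point has a neighbourhood all of whose clopen subsets $Z$ satisfy $K[Z]=K'[Z]$.}
\end{equation}

\subsection{A set with exact copies everywhere}

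Fix a compact open subgroup $U\le A$ and a finite symmetric set $S$ with $A=\langle U\cup S\rangle$. Consider the connected graph with vertex set $A/U$ and edges $(aU,asU)$, for $a\in A$ and $s\in S$. Its base vertex is $U$. For $v=aU$, put $U_v=aUa^{-1}$. Since $A$ is simple and not compact, $\bigcap_vU_v=\{1\}$.

By Lemma~\ref{lem:small}(i), we can fix a clopen partition $\mc P$ of $X$ such that every element of each symmetric difference $U\mathbin{\triangle}sUs^{-1}$, $s \in S$, displaces a part. Say that an edge $(v,w)$ \textbf{cuts} a clopen set $Z$ if $U_v[Z]\ne U_w[Z]$. An edge that cuts $Z$ also cuts every larger clopen set.

\begin{lem}\label{lem:cut}
If $(aU,asU)$ cuts $Z$, then $Z$ properly contains $a\beta$ for some $\beta\in\mc P$. In particular, this edge cuts no subset of a part of $a\mc P$.
\end{lem}

\begin{proof}
Some element $g$ of $a(U\mathbin{\triangle}sUs^{-1})a^{-1}$ is supported in $Z$. It displaces some $a\beta$, so $Z$ contains the disjoint sets $a\beta$ and $ga\beta$.
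\end{proof}

Given a clopen set $Y$, put $R=U[Y]$. A \textbf{cell} is the restriction to $Y$ of an element $f\in F$. We denote it by its image $\gamma=fY$, but the map is part of the data. It transports subsets of $Y$, subgroups of $F[Y]$ and measures on $F[Y]$ to $\gamma$. Write $R_\gamma=fRf^{-1}$. The \textbf{swap} of disjoint cells $f_1Y$ and $f_2Y$ is the involution that agrees with $f_2f_1^{-1}$ on $f_1Y$ and is trivial outside the two cells.

\begin{prop}\label{prop:cells}
There is a non-empty proper clopen set $Y$ with the following properties.
\begin{enumerate}[(i)]
\item Let $K\le A$ be compact and open, let $Z$ be clopen, and let $O$ be a non-empty open set disjoint from $Z$. Then there is a cell $\gamma\subseteq O$ with $K[Z\cup\gamma]=K[Z]\times R_\gamma$. In particular $K[\gamma]=R_\gamma$.
\item The swap of any two disjoint cells lies in $A$.
\end{enumerate}
\end{prop}

\begin{proof}
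For $a\in A$ and $\beta\in\mc P$, call $a\beta$ an exact copy of $\beta$ if $U[a\beta]=aU[\beta]a^{-1}$. Let $Z$ be non-empty and clopen. As $U[Z]\neq\{1\}$, some edge cuts $Z$. Choose such an edge $(aU,asU)$ closest to the base vertex. Then $U[Z]=U_{aU}[Z]$, so the set $a\beta\subseteq Z$ given by Lemma~\ref{lem:cut} is an exact copy.

Let $X_\beta$ be the set of points all of whose neighbourhoods contain an exact copy of $\beta$. Since $\mc P$ is finite, these closed sets cover $X$. They are $A$-invariant by \eqref{eq:germ}. By minimality, $X_\beta=X$ for some $\beta$.

Property (i) holds with this $\beta$ in place of $Y$. Indeed, by Lemma~\ref{lem:small}(ii) and \eqref{eq:germ}, there is a non-empty clopen set $O'\subseteq O$ such that
\[
K[Z\cup O']\le K[Z]\times K[X\setminus Z]\quad\text{and}\quad K[O']=U[O'].
\]
Any exact copy of $\beta$ in $O'$ will do.

Using this twice, choose $Y\neq X$ to be a union of two disjoint exact copies of $\beta$ such that $U[Y]$ is the product of their rigid stabilisers. Given $K$, $Z$ and $O$, shrink $O$ so that $gO\cap Y=\emptyset$ for some $g\in A$. Two more applications give an embedding $\phi\colon Y\to O$, agreeing locally with elements of $A$, such that $K[Z\cup\phi Y]=K[Z]\times\phi R\phi^{-1}$. The map $g\phi$ extends to an involution in $F$, so $\phi$ is a cell. This proves (i).

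A swap of cells is a double transposition in a copy of $\Sym(4)\le F$ that permutes four copies of $\beta$. Hence it lies in $[F,F]=A$.
\end{proof}

We fix such a set $Y$ from now on.

\section{Markers}\label{sec:markers}

For a compact subgroup $W\le F$, let $\mc H(W)$ be the convolution $*$-algebra of locally constant functions on $W$. We regard its elements as measures on $F$, using the Haar probability measure $p_W$. We omit representations from the notation when they are clear.

Let $\xi$ be a non-zero vector in a unitary representation of $G$. A \textbf{move on} a clopen set $Z$ replaces $\xi$ by a non-zero vector $x\xi$, where $x$ is a compactly supported complex measure on $A[Z]$. Such a move preserves every condition $p\xi=\xi$ in which $p$ is a measure on $A[X\setminus Z]$. We use this throughout without comment.

\begin{lem}\label{lem:units}
Let $\beta$ be non-empty and clopen, let $K$ be a compact open subgroup of $F[\beta]$, and let $d\ge1$. There are a compact group $K\le K^+\le F[\beta]$ and matrix units $(e_{ij})_{1\le i,j\le d}$ in $\mc H(K^+\cap A)$ that commute with $K$ and satisfy $e_{11}p_K\ne0$.
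\end{lem}

\begin{proof}
Let $k=d+5$. Choose successively finer $K$-invariant partitions $\{\beta\}=\mc Q_0,\mc Q_1,\dots,\mc Q_k$, nested parts $\delta_i\in\mc Q_i$, and elements $u_i\in K[\delta_{i-1}]$ displacing $\delta_i$. This is possible because $K[\delta_{i-1}]\ne\{1\}$.

Let $\mc O$ be the $K$-orbit of $\delta_k$. The pairs $\{\delta_k,u_i\delta_k\}$ lie in distinct $K$-orbits, since the $i$th pair is first separated by $\mc Q_i$. Let $\Sigma$ be the irreducible representation of $\Sym(\mc O)$ of shape $(|\mc O|-2,2)$. The permutation representation on $2$-subsets of $\mc O$ is $\Sigma\oplus\mathbb C^{\mc O}$, so $\dim\Sigma^K\ge k-1\ge d$.

Let $K^+$ be the enlargement of $K$ with respect to $\mc Q_k$. It maps onto $\Sym(\mc O)$, so the image of $K^+\cap A$ contains $\Alt(\mc O)$. As $|\mc O|\ge6$, the representation $\Sigma$ is irreducible for $K^+\cap A$. Thus $\End(\Sigma)$ is a summand of $\mc H(K^+\cap A)$, on which $K$ acts by conjugation through $\Sigma$. Take matrix units in $\End(\Sigma^K)$. They commute with $K$, and $e_{11}p_K$ is non-zero on $\Sigma$.
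\end{proof}

\begin{defn}
A \textbf{marker} is a non-zero projection $e\in\mc H(W)$, where $W$ is a compact open subgroup of $A[Y]$. Once $e$ is fixed, a vector is \textbf{marked} at a cell $\gamma=fY$ if it is fixed by $fef^{-1}$. It is \textbf{plain} at $\gamma$ if it is fixed by $R_\gamma$.

A \textbf{task} is a triple $(K,C,\gamma)$, where $K\le A$ is compact and open, $C=KCK$ is a compact subset of $G$ containing $K$, and $\gamma$ is a cell with $C\cap G[X\setminus\gamma]\subseteq K$.
\end{defn}

\begin{prop}\label{prop:marker}
Given finitely many tasks and $\varepsilon>0$, there is a marker with the following property. Let $(K,C,\gamma)$ be an $F$-conjugate of one of the tasks, and let $Z\supseteq\gamma$ be clopen. Let $\xi\neq0$ be marked at $\gamma$ and fixed by $K[Z\setminus\gamma]$. Then a move on $Z$ gives a $K[Z]$-fixed unit vector $\zeta$ with
\[
|\ip{g\zeta}{\zeta}|\le\varepsilon\qquad\text{for all } g\in(C\cap G[Z])\setminus K.
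\]
\end{prop}

\begin{proof}
After conjugating the tasks, and twisting the representation accordingly, we may assume that they are $(K_j,C_j,Y)$.

\emph{The marker.} Put $M=\bigcap_jK_j[Y]$. By the definition of a task, each element of the compact set $C_j\setminus(M\times K_j[X\setminus Y])$ moves a point of $Y$. Choose an $M$-invariant partition $\mc B$ of $Y$ such that all these elements displace a part. Let $M'\le M$ be the kernel of the action on $\mc B$, and put $L_j=M'\times K_j[X\setminus Y]$. Then
\begin{equation}\label{eq:displace}
\text{every element of } C_j\setminus L_j \text{ displaces a part of }\mc B.
\end{equation}
Choose $0<\delta<1$ with $\delta/(1-\delta)\le\varepsilon$, and then $d$ with $|C_j/L_j|\,d^{-1/2}\le\delta$ for all $j$.

For $\beta\in\mc B$, let $M_\beta\le F[\beta]$ be the group induced by $M'$ on $\beta$. Apply Lemma~\ref{lem:units} to $M_\beta$, obtaining $M_\beta^+$ and matrix units $e^\beta_{ik}$. These commute with every $L_j$. Set
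\[
W=A\cap\prod_\beta M_\beta^+,\qquad e=p_{M'}\prod_\beta e^\beta_{11}.
\]
Then $e$ is a projection in $\mc H(W)$. It is non-zero because $e\prod_\beta p_{M_\beta}=\prod_\beta e^\beta_{11}p_{M_\beta}\ne0$.

\emph{The move.} Fix a task and drop the index $j$. Put $H=K[Z]$ and $H_0=H\cap L=M'\times K[Z\setminus Y]$. Normalise $\xi$. For each map $\chi\colon\mc B\to\{1,\dots,d\}$, the vector
\[
\xi_\chi=\prod_\beta e^\beta_{\chi(\beta)1}\,\xi
\]
is an $H_0$-fixed unit vector. Put $\varphi_\chi(g)=\ip{g\xi_\chi}{\xi_\chi}$.

Suppose that $g\in G$ displaces $\beta\in\mc B$. The projections $f_i=ge^\beta_{ii}g^{-1}$ are mutually orthogonal and supported on $g\beta$, so they commute with all $e^\beta_{ik}$. Let $i=\chi(\beta)$, and let $\chi'$ be obtained from $\chi$ by changing its value at $\beta$ to $1$. Then
\[
|\varphi_\chi(g)|=|\ip{g\xi_\chi}{f_i\xi_\chi}|\le\|f_i\xi_\chi\|=\|f_i\xi_{\chi'}\|.
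\]
Since $\sum_i\|f_i\xi_{\chi'}\|^2\le1$, the mean of $|\varphi_\chi(g)|$ over all $\chi$ is at most $d^{-1/2}$.

The set $C\cap G[Z]$ is a union of at most $|C/L|$ left cosets of $H_0$, and $\varphi_\chi$ is constant on each. By \eqref{eq:displace}, we can choose $\chi$ so that the sum of $|\varphi_\chi|$ over the cosets other than $H_0$ is at most $\delta$.

Let $\zeta=p_H\xi_\chi$. Then $\ip{g\zeta}{\zeta}$ is the mean of $\varphi_\chi$ over $HgH/H_0$. Hence $\|\zeta\|^2\ge(1-\delta)/|H:H_0|$, while $|\ip{g\zeta}{\zeta}|\le\delta/|H:H_0|$ for $g\in(C\cap G[Z])\setminus H$. Normalising $\zeta$ completes the proof.
\end{proof}

\section{Restoring invariance}\label{sec:restore}

\subsection{The standard tasks}

Use Proposition~\ref{prop:cells} to make the following choices.
\begin{itemize}
\item For each $\beta\in\mc P$, choose a cell $\gamma_\beta\subseteq\beta$ with $U[\gamma_\beta]=R_{\gamma_\beta}$.
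\item Choose disjoint cells $Y_1,\dots,Y_5\subseteq Y$ with $U[Y_i]=R_{Y_i}$. Put $Y_0=Y\setminus(Y_1\cup\dots\cup Y_5)$.
\item Choose disjoint cells $Y_2',\dots,Y_5'\subseteq Y_1$ with
\[
U[Y_0\cup Y_2'\cup\dots\cup Y_5']=U[Y_0]\times R_{Y_2'}\times\dots\times R_{Y_5'}.
\]
Let $h\in A[Y]$ be the product of the swaps of $Y_i$ and $Y_i'$, for $2\le i\le 5$.
\end{itemize}
The \textbf{standard tasks} are the triples $(U,U,\gamma)$, where $\gamma$ is $Y$, $hY_1$ or one of the $\gamma_\beta$. In this section and the next, $e$ is any marker given by Proposition~\ref{prop:marker} for a finite list of tasks that includes the standard ones.

The \textbf{children} of a cell $fY$ are the cells $fY_1,\dots,fY_5$, and its \textbf{remainder} is $fY_0$. A vector is plain at the remainder if it is fixed by $fU[Y_0]f^{-1}$. A vector that is plain at a cell is plain at its children and its remainder. One marker suffices to go back.

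\begin{lem}\label{lem:merge}
A non-zero vector can be made plain at a cell $\gamma$, by moves on $\gamma$, in each of the following cases:
\begin{enumerate}[(i)]
\item it is marked at $\gamma$;
\item it is marked at the first child of $\gamma$, and plain at the other children and at the remainder.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\gamma=Y$. In case (i), use the task $(U,U,Y)$ with $Z=Y$. In case (ii), first apply $h$. The new vector is marked at $hY_1$. It is also fixed by $U[Y\setminus hY_1]$, since $Y\setminus hY_1=Y_0\cup Y_2'\cup\dots\cup Y_5'$. Now use the task $(U,U,hY_1)$ with $Z=Y$.
\end{proof}

\subsection{Arbitrary loss of invariance}

The next result is what allows us to work without any self-similarity. The subgroup $M$ is arbitrary, while the marker stays the same.

\begin{prop}\label{prop:repair}
For each open subgroup $M\le A[Y]$ there is an integer $c(M)$ with the following property. Let $fY,\gamma_1,\dots,\gamma_{c(M)}$ be disjoint cells, and let $\xi\ne0$ be fixed by $fMf^{-1}$ and marked at each $\gamma_i$. Then moves on the union of these cells make $\xi$ plain at all of them.
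\end{prop}

\begin{proof}
We may assume that $f=1$. By compactness, there is a finite subtree $T$ of the graph on $A/U$, containing the base vertex, such that $L=\bigcap_{v\in T}U_v$ satisfies $L[Y]\le M$. Write its edges as $(a_iU,a_is_iU)$, oriented away from the base vertex.

We prove the following for every clopen $Z\subseteq Y$; the case $Z=Y$ is the proposition.
\begin{quote}
There is $c_Z$ such that a non-zero $L[Z]$-fixed vector, marked at $c_Z$ disjoint cells outside $Y$, can be made $U[Z]$-fixed and plain at those cells, by moves on the union of $Z$ and those cells.
\end{quote}
Let $u(Z)$ be the number of edges of $T$ that cut $Z$, and let $w(Z)$ be the number of pairs $(i,\beta)$ with $\beta\in\mc P$ and $a_i\beta\subseteq Z$. Both numbers are monotone in $Z$. We use induction on $u(Z)+w(Z)$.

If $u(Z)=0$, then $U[Z]=L[Z]$, and we take $c_Z=0$. Otherwise, choose an edge $(v,a_is_iU)$ of $T$, with $v=a_iU$, that cuts $Z$ and is closest to the base vertex. Then
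\begin{equation}\label{eq:same}
U[Z']=U_v[Z']\quad\text{for every clopen } Z'\subseteq Z.
\end{equation}
By Lemma~\ref{lem:cut}, $Z$ contains some $a_i\beta$. Let $\gamma=a_i\gamma_\beta$. The chosen edge does not cut $\gamma$, so $u(\gamma)<u(Z)$. Also $w(Z\setminus\gamma)<w(Z)$. By induction, using $c_\gamma+c_{Z\setminus\gamma}$ marked cells, we can make the vector fixed by both $U[\gamma]$ and $U[Z\setminus\gamma]$.

By \eqref{eq:same}, $U[\gamma]=a_iU[\gamma_\beta]a_i^{-1}=R_\gamma$, so the vector is now plain at $\gamma$. Swap $\gamma$ with one further marked cell. That cell becomes plain and $\gamma$ becomes marked. The vector is still fixed by $U[Z\setminus\gamma]=U_v[Z\setminus\gamma]$. Since $(U_v,U_v,\gamma)$ is conjugate to a standard task, a move on $Z$ makes the vector fixed by $U_v[Z]=U[Z]$. So we can take $c_Z=c_\gamma+c_{Z\setminus\gamma}+1$.
\end{proof}

\section{Tempered representations supply markers}\label{sec:supply}

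\subsection{Wreath products}

Recall that $e\in\mc H(W)$. Choose a $W$-invariant partition $\mc Q$ of $Y$ so fine that the kernel $L$ of the action of $W$ on $\mc Q$ satisfies $L\le R$ and $e=ep_L$. Put $q=|\mc Q|$. Let $\widehat W$ be the corresponding enlargement, and let $D$ be the kernel of its action on $\mc Q$, so that $W\cap D=L$. The group $\Lambda=\prod_{Q\in\mc Q}L[Q]$ is an open normal subgroup of $\widehat W$, and $\Lambda\le L$.

Given $N$ disjoint cells, call the images of the parts of $\mc Q$ their \textbf{pieces}. The group $W\wr\Sym(N)$ acts on the union of the cells. Let $\Gamma_N\le F$ be its enlargement with respect to the pieces. Then
\[
\overline\Gamma_N:=\Gamma_N/\Lambda^N\cong\prod_{\mc O}\overline W_{\mc O}\wr\Sym(N|\mc O|),
\]
where the finite groups $\overline W_{\mc O}$ do not depend on $N$.

A \textbf{label} is a pair $t=(\mc O,\sigma)$, where $\sigma$ is an irreducible representation of $\overline W_{\mc O}$. Let $\ell$ be the number of labels. We use the standard representation theory of wreath products \cite[Chapter~I, Appendix~B]{Mac}. The irreducible representations of $\overline\Gamma_N$ correspond to tuples of partitions $\kappa=(\kappa^t)$ with $\sum_\sigma|\kappa^{(\mc O,\sigma)}|=N|\mc O|$ for each $\mc O$. They have the following properties.
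\begin{enumerate}[(a)]
\item In each irreducible constituent of the restriction of $\kappa$ to $D^N$, the label $t$ occurs on exactly $|\kappa^t|$ pieces.
\item Let $\mu$ be an irreducible representation of $\overline\Gamma_1$ with $\mu^t\subseteq\kappa^t$ for all $t$. Then the restriction of $\kappa$ to $\overline\Gamma_1\times\overline\Gamma_{N-1}$ contains some $\mu\otimes\nu$, with $\nu^t\subseteq\kappa^t$ and $|\nu^t|=|\kappa^t|-|\mu^t|$. This follows from the Littlewood--Richardson rule.
\item Under Plancherel measure, conditioned on the sizes $|\kappa^t|$, each $\kappa^t$ is distributed according to the Plancherel measure of a symmetric group.
\end{enumerate}
Fix $\theta>0$. Call $\kappa$ \textbf{wide} if some $\kappa^t$ has a row or a column of length greater than $\theta N$.

\begin{lem}\label{lem:wreath}\leavevmode
\begin{enumerate}[(i)]
\item The wide representations of $\overline\Gamma_N$ have total Plancherel measure at most $\pi_N:=2\ell\,2^{qN}/\lceil\theta N\rceil!$.
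\item Suppose that $\kappa$ is not wide and has a non-zero $L^N$-fixed vector. Then it has a non-zero vector that is marked at all but at most $2q\ell\theta N$ of the cells.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By the Robinson--Schensted correspondence, the first row of a Plancherel-distributed partition of $k$ has the same law as the length of the longest increasing subsequence of a uniform permutation of $k$ letters. So it has length at least $j$ with probability at most $\binom kj/j!$. The same holds for the first column. Now use (c), with $k\le qN$.

(ii) Some irreducible constituent $\rho_1\otimes\dots\otimes\rho_N$ of the restriction of $\kappa$ to $D^N$ has a non-zero $L^N$-fixed vector. Let $b_i^t$ be the number of pieces that have label $t$ in $\rho_i$. By (a), $|\kappa^t|=\sum_ib_i^t$.

Since $W\cap D=L$ and $\rho_i^L\ne0$, Mackey's formula shows that the restriction of $\Ind_D^{\widehat W}\rho_i$ to $W$ contains $\mathbb C[W/L]$. The projection $e$ is non-zero on $\mathbb C[W/L]$. Hence it is non-zero on some irreducible constituent $\mu_i$ of $\Ind_D^{\widehat W}\rho_i$. We have $|\mu_i^t|=b_i^t\le q$.

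We now split off the representations $\mu_i$ one at a time, using (b). Let $\nu$ be the tuple that remains at a given step. Then $\nu^t\subseteq\kappa^t$, and $|\nu^t|$ is the sum of $b^t_i$ over the unused indices $i$. If $|\nu^t|>2q\theta N$, then $\nu^t$ is not covered by its first $q-1$ rows and first $q-1$ columns. So it contains the $q\times q$ square, and hence every $\mu_i^t$.

Consequently we can continue until every unused $i$ has a label $t$ with $b_i^t\ge1$ and $|\nu^t|\le2q\theta N$. At most $2q\ell\theta N$ indices are then unused. The restriction of $\kappa$ contains the tensor product of the used $\mu_i$, and $e$ is non-zero on each factor.
\end{proof}

\subsection{Routes}

The \textbf{comb of length $m$} in a cell is obtained by dividing the cell into its children and remainder, then dividing the fifth child, then its fifth child, and so on, $m$ times in all. It has $m$ remainders and $4m+1$ undivided cells, called \textbf{leaves}.

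For each $Q\in\mc Q$, choose a cell $\gamma_Q\subseteq Q$ with $U[\gamma_Q]=R_{\gamma_Q}$. Fix $m,n\ge1$ and a cell $\alpha_0$. A \textbf{route} is a sequence of $n$ choices. At stage $j$ we choose a leaf $fY$ of the comb of length $m$ in $\alpha_{j-1}$ and a part $Q\in\mc Q$, and we set $\alpha_j=f\gamma_Q$. The other $4m$ leaves are the \textbf{cells of stage $j$}.

There are $((4m+1)q)^n$ routes, and each has $N=4mn$ disjoint cells. A vector that is plain at $\alpha_0$ is plain at every $\alpha_j$, and at all leaves and remainders of all these combs.

\begin{lem}\label{lem:route}
Fix $m$ and $\theta$, and let $n$ be sufficiently large. Let $\xi\ne0$ be a vector in a tempered representation $\pi$ of $G$, plain at $\alpha_0$. Then for some route, a move on the union of its $N$ cells gives a $\Lambda^N$-fixed vector that is marked at all but at most $2q\ell\theta N+2$ of them.
\end{lem}

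\begin{proof}
For a route $r$, let $\Gamma_r$ be the group $\Gamma_N$ built on its cells. Let $z_r\in\mc H(\Gamma_r)$ be the central projection onto the wide representations of $\overline\Gamma_N$.

\emph{An estimate in $\lambda_F$.} Fix a probability measure $\omega$ on $X$ with full support. For $g\in F$, call $\omega(g^{-1}Z)$ the $g$-mass of $Z$. Let $\Omega_r$ be the set of $g\in F$ such that, whenever $j<j'$, every piece of a cell of stage $j$ has strictly larger $g$-mass than every piece of a cell of stage $j'$. This set is clopen.

The sets $\Omega_r$ cover $F$. Indeed, given $g$, choose at each stage a piece $fQ$ of least $g$-mass among the pieces of all the leaves. Every piece at a later stage is a proper clopen subset of $fQ$, so it has strictly smaller $g$-mass.

Let $\Gamma_r^0\le\Gamma_r$ be the subgroup that preserves the union of the cells of each stage. Its image in $\overline\Gamma_N$ has order $|\overline\Gamma_{4m}|^n$. For $g\in\Omega_r$, the $g$-masses determine the stage of each piece. Therefore $x\Omega_r\cap\Omega_r=\emptyset$ for all $x\in\Gamma_r\setminus\Gamma^0_r$. As a function on $\Gamma_r$, the projection $z_r$ satisfies $|z_r|\le z_r(1)\le|\overline\Gamma_N|\,\pi_N$. Writing $1_{\Omega_r}$ for the multiplication operator on $L^2(F)$, we obtain
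\[
\|1_{\Omega_r}\lambda_F(z_r)\|^2=\|1_{\Omega_r}\lambda_F(z_r)1_{\Omega_r}\|\le\int_{\Gamma_r^0}|z_r|\,dp_{\Gamma_r}\le|\overline\Gamma_{4m}|^n\,\pi_N .
\]
Now $\pi_N$ decays superexponentially in $n$, while the number of routes grows exponentially. So for large $n$ we have $\sum_r\|1_{\Omega_r}\lambda_F(z_r)\|^2\le1/4$. For each unit vector $\eta\in L^2(F)$ it follows that
\[
1\le\sum_r\|1_{\Omega_r}\eta\|^2\le\frac12+2\sum_r\|(1-\lambda_F(z_r))\eta\|^2 .
\]
Thus $\|\lambda_F(\sum_rz_r)\|$ is strictly less than the number of routes.

\emph{Transfer to $\pi$.} The representation $\tilde\pi=\Ind_A^F(\pi|_A)$ is tempered. Its space is graded by the abelian group $F/A$, and we regard $\xi$ as a vector of trivial degree. For every compactly supported measure $x$ we have $\|\tilde\pi(x)\|\le\|\lambda_F(x)\|$; to see this, convolve $x$ with $p_K$ and let the compact open subgroup $K$ shrink. Hence $(1-z_r)\xi\ne0$ for some route $r$.

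Since $\xi$ is plain at the cells of $r$, the vector $(1-z_r)\xi$ is fixed by $L^N$. It therefore generates a representation of $\overline\Gamma_N$ with no wide constituents, and one of its constituents has a non-zero $L^N$-fixed vector. By Lemma~\ref{lem:wreath}(ii), the span of $\Gamma_r\xi$ contains a non-zero $\Lambda^N$-fixed vector that is marked at all but at most $2q\ell\theta N$ cells.

These conditions are given by measures on $A$, so they also hold for a non-zero homogeneous component of this vector. The degree of that component lies in the image of $\Gamma_r$ in $F/A$. Now $\Gamma_r$ is generated by conjugates of the subgroup $\Gamma_2$ built on any two of its cells, so $\Gamma_2$ has the same image. Apply an element of $\Gamma_2$ of the opposite degree. This preserves $\Lambda^N$-invariance and destroys at most two marks. The resulting vector lies in the span of $(\Gamma_r\cap A)\xi$, so it is obtained from $\xi$ by a move in $\pi$.
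\end{proof}

\subsection{A surplus of markers}

Say that a vector has a \textbf{reservoir of $s$ markers} in a cell $B$ if some comb in $B$, of length $k$ say, has the following properties:
\begin{itemize}
\item the vector is plain at each remainder, and plain or marked at each leaf;
\item it is marked at the $k$ leaves that are first children;
\item it is marked at $s$ further leaves.
\end{itemize}
Such a vector can be made plain at $B$ by moves on $B$, even if $s=0$. To do so, use Lemma~\ref{lem:merge}(i) at the marked leaves that are not first children. Then use Lemma~\ref{lem:merge}(ii) from the bottom of the comb upwards.

\begin{prop}\label{prop:supply}
Let $B$ and $\alpha_0$ be disjoint cells and let $s\ge0$. Let $\xi\ne0$ be a vector in a tempered representation of $G$, plain at $B$ and at $\alpha_0$. Then moves on $B\cup\alpha_0$ give a vector that is plain at $\alpha_0$ and has a reservoir of $s$ markers in $B$.
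\end{prop}

\begin{proof}
In the notation of Proposition~\ref{prop:repair}, put
\[
c_1=c(\Lambda),\qquad c_2=\max_{Q\in\mc Q}\,c\bigl(R_{\gamma_Q}\times U[Y\setminus\gamma_Q]\bigr).
\]
Choose $m\ge1$ with $m\ge4c_2$, and choose $\theta$ so that $(1+c_1)\,2q\ell\theta\le1/16$. Apply Lemma~\ref{lem:route} with $n$ large. Of the $N=4mn$ cells of the route, all but $b$ become marked, where $b\le2q\ell\theta N+2$.

The comb of length $mn$ in $B$ has $N+1$ leaves, all of them plain. Swap the $N-b$ marked cells with leaves of this comb, including all of its $mn$ first children. This gives a reservoir of $3mn-b$ markers in $B$, and the cells that were marked become plain. We now spend markers from the reservoir to make the vector plain at $\alpha_0$ again. Each leaf of the reservoir that we use becomes plain.

The $b$ unmarked cells of the route are $\Lambda$-fixed. By Proposition~\ref{prop:repair}, making them plain costs at most $c_1b$ markers.

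The vector is still plain at $\alpha_n$. Suppose that it is plain at $\alpha_j=f\gamma_Q$, where $j\ge1$. No move has touched $f(Y\setminus\gamma_Q)$, so the vector is fixed by $f(R_{\gamma_Q}\times U[Y\setminus\gamma_Q])f^{-1}$. We make it plain at $fY$ at a cost of at most $c_2$ markers. It is then plain at all leaves and remainders of the comb in $\alpha_{j-1}$. Working up this comb, we swap a marker into each first child and apply Lemma~\ref{lem:merge}(ii). This costs $m$ markers and makes the vector plain at $\alpha_{j-1}$.

After $n$ such steps the vector is plain at $\alpha_0$. The number of markers left in the reservoir is at least
\[
3mn-(1+c_1)b-n(c_2+m)\ \ge\ \tfrac32mn-2(1+c_1).
\]
For large $n$ this exceeds $s$. In particular the reservoir does not run out during the process.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
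Let $\pi$ be a non-zero tempered representation of $G$. Every sufficiently small compact open subgroup $K\le A$ fixes a non-zero vector $\xi$. Fix such a pair $K,\xi$, a compact set $C=KCK\subseteq G$ containing $K$, and $\varepsilon>0$. We shall find a $K$-fixed unit vector $\zeta$ with
\begin{equation}\label{eq:goal}
|\ip{g\zeta}{\zeta}|\le\varepsilon\quad\text{for all } g\in C\setminus K .
\end{equation}
This suffices. It shows that the positive definite function $1_K$ is a limit of matrix coefficients of $\pi$, uniformly on compact sets, so $\ell^2(G/K)$ is weakly contained in $\pi$. As $K$ shrinks, the spaces $\ell^2(G/K)$ have dense union in $L^2(G)$. Hence $\lambda_G$ is weakly contained in $\pi$.

\emph{Choice of the marker.} By Lemma~\ref{lem:small}(ii), there is a non-empty clopen set $O$ with $C\cap G[O]\subseteq K$. By Theorem~\ref{thm:GR}, there is a cell $\gamma'$ whose complement $O'$ is properly contained in $O$. Choose a cell $B'\subseteq O'$ and put $Z=O'\setminus B'$. By Proposition~\ref{prop:cells}, there is a cell $B\subseteq O\setminus O'$ with
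\[
K[Z\cup B]=K[Z]\times R_B .
\]
Let $\gamma$ be the image of $\gamma'$ under the swap of $B$ and $B'$. Then $X\setminus\gamma=Z\cup B\subseteq O$, so $(K,C,\gamma)$ is a task. Let $e$ be the marker given by Proposition~\ref{prop:marker} for $\varepsilon$, this task and the standard tasks.

\emph{Construction of $\zeta$.} Choose a cell $\alpha_0\subseteq\gamma$ with $K[\alpha_0]=R_{\alpha_0}$. The vector $\xi$ is plain at $B$ and at $\alpha_0$. Write $\gamma=fY$, and define the open subgroup $M\le A[Y]$ by
\[
fMf^{-1}=R_{\alpha_0}\times K[\gamma\setminus\alpha_0].
\]
By Proposition~\ref{prop:supply}, moves on $B\cup\alpha_0$ give an $fMf^{-1}$-fixed vector with a reservoir of $c(M)+1$ markers in $B$. Spend $c(M)$ of these to make the vector plain at $\gamma$, using Proposition~\ref{prop:repair}. Swap one more into $\gamma$. Then make the vector plain at $B$.

None of these moves touches $Z$. So the resulting vector is marked at $\gamma$ and fixed by $K[Z]\times R_B=K[X\setminus\gamma]$. Proposition~\ref{prop:marker}, applied to the task $(K,C,\gamma)$ and the clopen set $X$, now gives \eqref{eq:goal}.
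\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:full}]
The action of $F$ is locally decomposable by \cite[Theorem~1.2]{GR}. It is expansive because the action of $\mathrm A(F)$ is \cite[Section~4.2]{GR}. By \cite[Corollary~1.6 and Theorem~1.7]{GR}, the group $\mathrm A(F)=[F,F]$ is open and compactly generated. Thus $F$ and $[F,F]$ belong to $\ms A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Let $G\in\ms R_{\LD}$. By \cite[Theorem~9.1]{GR}, the group $\ms L(G)$ contains $G$ as an open subgroup and is a directed union of open subgroups $F_i\in\ms A$. So $C^*_r(\ms L(G))$ is the inductive limit of the simple algebras $C^*_r(F_i)$, and is therefore simple.

If $G\in\ms S_{\LD}$, then $G\le F_i$ for some $i$, by compact generation. The group $[F_i,F_i]$ is open and normal in $F_i$, and $G$ is non-discrete and topologically simple, so $G\le[F_i,F_i]$. This last group lies in $\ms A\cap\ms S_{\LD}$ by \cite[Theorem~8.3]{GR}.
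\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reps}]
A non-zero tempered representation $\pi$ is faithful on $C^*_r(G)$, so the isotypic projection of each irreducible representation of $K$ has non-zero image. Suppose that $\pi(C^*_r(G))$ contains a non-zero compact operator. By simplicity it consists of compact operators, so $p_KC^*_r(G)p_K$ is finite-dimensional. This is impossible, since $K\backslash G/K$ is infinite. Hence all multiplicities are infinite. Taking $\pi$ irreducible also shows that $G$ is not of type~I.
\end{proof}

\section{Open questions}\label{sec:questions}

Compact generation of $A$ was used only to obtain the finite partition $\mc P$ in Lemma~\ref{lem:cut}. It is not clear whether compressibility alone would be enough.

\begin{que}
Let $F$ be a non-discrete, locally decomposable, piecewise full t.d.l.c.\ group whose action on the Cantor space is minimal and compressible. Must $F$ be C*-simple?
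\end{que}

Local decomposability, on the other hand, is used in almost every step.

\begin{que}
Is there a C*-simple group in $\ms S\setminus\ms S_{\LD}$?
\end{que}

\end{document}
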